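\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{conjecture}{Conjecture}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\CC}{CC}
\DeclareMathOperator{\Ss}{SS}

\title[Monodromy of Schubert intersections]{Reflections and transvections in the monodromy of Schubert intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}
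\subjclass[2020]{14N15, 14D05, 16G20}
\keywords{Galois groups, monodromy, Schubert calculus, canonical bases}

\begin{document}

\begin{abstract}
We study the monodromy of a general intersection of Schubert varieties, of any dimension, in a complex Grassmannian or two-step flag manifold. Every component of the discriminant along which cohomology specializes injectively acts on some irreducible constituent of the cohomology as a reflection or a transvection, however singular the fibers over it may be. The resulting groups are full symplectic groups, full orthogonal groups, or simply laced Weyl groups. In dimension zero the hypothesis is automatic, so a doubly transitive Galois group is the full symmetric group. These results follow from a determination of all simple summands of the direct image sheaf: there is exactly one for each component of its singular support. We prove this by deforming cycles of tangent vectors into correspondences and computing their traces.
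\end{abstract}

\maketitle

\section*{Introduction}

The solutions of an enumerative problem are permuted as its data move around loops. The resulting Galois group was studied by Jordan~\cite{J} and, a century later, by Harris~\cite{Ha}. When the solutions form a variety of positive dimension, the loops act on its cohomology. In both settings, the usual way to show that the group is large begins with a degeneration having exactly one ordinary double point. This gives Harris a transposition. It gives Deligne~\cite[\S4.4]{WeilII} and Beauville~\cite{Be} the reflections and transvections with which they determine the monodromy of hyperplane sections and complete intersections.

Such degenerations are hard to find in the Schubert calculus. The flags supply few parameters, and it is difficult to control how many singular points appear at once. We show that reflections and transvections are nevertheless present, on a suitable constituent of the cohomology.

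Three examples show what can happen. The two lines meeting four lines in $\mathbb P^3$ come together along a hypersurface in the space of data, and a loop around it acts on $H^0$ as a reflection. The lines meeting five general planes in $\mathbb P^4$ form a curve of genus one. This curve can acquire a node, and a loop then acts on $H^1$ as a transvection. Finally, the lines meeting three lines in $\mathbb P^3$ form a conic, which breaks into two pencils when two of the given lines meet. Here the monodromy is trivial. Instead, the special fiber has a cohomology class that vanishes on nearby fibers. Our main result says that every component of the discriminant exhibits one of these three behaviors.

Earlier work concerns finite intersections. Vakil~\cite{Va} gave a recursive criterion for a Galois group to contain the alternating group, and he and Derksen found Schubert problems where it does not. Leykin and Sottile~\cite{LS} computed many groups numerically. Brooks, Mart\'in del Campo, and Sottile~\cite{BMS} proved that Schubert problems of lines have at least alternating Galois groups, and conjectured that these are symmetric groups. Sottile and White~\cite{SW} proved double transitivity for special Schubert problems and for problems involving $2$- or $3$-dimensional subspaces. See~\cite{MSW,SY} for later developments.

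We work over $\C$. A \emph{Schubert intersection} will be a nonempty intersection of general translates of Schubert varieties in a Grassmannian or a two-step flag manifold. It may be singular, so we replace it by the natural resolution $X$ of Subsection~\ref{SS:Schubert}. This does not change a finite intersection. The varieties $X$ form a projective family over a product of flag manifolds. A \emph{discriminant component} is an irreducible hypersurface $D$ consisting of critical values of this family. Write $X_0$ for the fiber over a general point of $D$, and $T_D$ for the local monodromy around $D$.

\begin{theorem}\label{T:main}
Let $D$ be a discriminant component of a Schubert intersection of any dimension. Suppose that the specialization map $H^*(X_0,\Q)\to H^*(X,\Q)$ is injective.
\begin{enumerate}
\item The monodromy representation $H^*(X,\Q)$ has an absolutely irreducible constituent $H_D$, with an invariant nondegenerate symmetric or alternating form, on which $T_D$ is a reflection or a transvection. Different components $D$ give nonisomorphic constituents.
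\item There is an orthogonal decomposition $H_D=H_1\oplus\dots\oplus H_k$ such that the conjugates of $T_D$ generate a group with Zariski closure $G_1\times\dots\times G_k$ on $H_D$. The $G_j$ are isomorphic to one another, and $G_j$ is $Sp(H_j)$, $O(H_j)$, or a Weyl group of type $A$, $D$, or $E$ in its reflection representation.
\end{enumerate}
\end{theorem}

There is no assumption on the number or type of the singular points of $X_0$, which need not be isolated. For curves, the hypothesis says that every connected component of $X_0$ is irreducible. In dimension zero it always holds, and we obtain the conjecture of~\cite{BMS} over $\C$.

\begin{corollary}\label{C:finite}
If the Galois group of a Schubert problem on a Grassmannian or a two-step flag manifold is doubly transitive or at least alternating, then it is the full symmetric group. This applies to all special Schubert problems and to all problems involving lines or planes in $\mathbb P^n$.
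\end{corollary}

Theorem~\ref{T:main} is the codimension one part of Theorem~\ref{T:summands}, which treats all codimensions and all acyclic quivers. The direct image of the constant sheaf of our family is a sum of Lusztig's canonical basis sheaves~\cite{Lu}. Kashiwara and Saito~\cite{KS} attached to each of these sheaves a component of its singular support, and this gives a necessary condition for a sheaf to occur. Theorem~\ref{T:summands} says that the condition is sufficient.

These results fall short of a complete description in two ways. Our proof stops at two-step flags, for a reason explained in Remark~\ref{R:three}. Also, in positive dimension we do not show that the constituents $H_D$ detect the whole monodromy group. We propose the following.

\begin{conjecture}
Theorem~$\ref{T:main}$ holds for flags with any number of steps, and the Lie algebra of the Zariski closure of the monodromy group acts faithfully on $\bigoplus_D H_D$.
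\end{conjecture}

Section~\ref{S:back} reformulates Schubert intersections in terms of quivers and recalls Lusztig's sheaves. In Section~\ref{S:mono} we deduce our theorems from a lower bound on the number of simple summands. Section~\ref{S:trace} reduces this bound, by a trace formula, to a lifting property of algebraic cycles. We prove that property in Section~\ref{S:lift}.

\section{Background}\label{S:back}

\subsection{Flags in representations of a quiver}

Fix a quiver without oriented cycles, and a vector space $M_i$ at each vertex $i$. Put
\[
 M=\bigoplus_i M_i,\qquad V=\bigoplus_{i\to j}\Hom(M_i,M_j),\qquad G=\prod_i GL(M_i).
\]
A \emph{type} is a sequence $\nu=(\beta_1,\dots,\beta_r)$ of dimension vectors with sum $\dim M$. Let $Y$ be the variety of flags of graded subspaces of $M$ whose successive quotients have these dimensions. It is a product of flag manifolds. Set
\[
 W=\{(y,v)\in Y\times V\mid v\text{ preserves }y\},\qquad d=\dim W.
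\]
This is a vector bundle over $Y$, so it is smooth and irreducible. The projection $\pi\colon W\to V$ is projective. Define $L_\nu=R\pi_*\C_W$ and
\[
 C=\{(w,\xi)\in W\times V^*\mid \xi\circ d\pi_w=0\},
\]
and let $\Lambda_\nu\subset T^*V=V\times V^*$ be the image of $C$. Then $\Lambda_\nu$ is closed and contains the singular support $\Ss(L_\nu)$~\cite[Proposition~5.4.4]{KSch}.

For an irreducible closed subvariety $S\subset V$, write $T^*_S$ for the closure of the conormal bundle of its smooth locus. Let $\cS$ be the set of those $S$ with $T^*_S\subset\Lambda_\nu$. These are closely related to the higher discriminants of Migliorini and Shende~\cite{MS}.

For any irreducible $S$, stratify $\pi^{-1}(S)$ by smooth varieties and apply generic smoothness to each stratum. This gives a smooth dense open subset $S^\circ\subset S$ such that
\begin{equation}\label{E:submersive}
 \im d\pi_w\supset T_{\pi(w)}S\qquad\text{whenever }\pi(w)\in S^\circ.
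\end{equation}
In particular, every irreducible hypersurface of critical values of $\pi$ belongs to $\cS$.

\subsection{Schubert intersections}\label{SS:Schubert}

Consider flags $E_1\subset E_2\subset\C^n$ of fixed dimensions, allowing $E_1=E_2$ to include Grassmannians. Take $m$ Schubert varieties, defined with respect to complete flags $F^1,\dots,F^m$. Let $r^s_{lj}$ be the dimension of $E_s\cap F^l_j$ on the open cell of the $l$th variety. Define $X$ to be the variety of flags $E_1\subset E_2$ together with subspaces
\[
 U^s_{lj}\subset E_s\cap F^l_j,\qquad \dim U^s_{lj}=r^s_{lj},
\]
that increase with $s$ and with $j$.

As in~\cite{DW}, use the star-shaped quiver with $m$ arms $\C^1\to\C^2\to\dots\to\C^n$ sharing their last vertex. Outside a subset of codimension two in $V$, all the maps are injective. This open set is a principal bundle, with connected structure group, over the space of tuples $(F^1,\dots,F^m)$. Over it, $X$ is the fiber of $\pi$ for a type $\nu$ with three terms. We may therefore study discriminant components and monodromy over $V$.

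A general fiber of $\pi$ is smooth. The equalities $U^s_{lj}=E_s\cap F^l_j$ hold on a dense open subset of $W$, and hence on a dense open subset of a general fiber. That subset is the intersection of the open Schubert cells, which is dense in the intersection of the Schubert varieties by Kleiman's theorem~\cite{Kl}. Thus $X$ is a resolution of that intersection.

\subsection{Lusztig's sheaves}

The trace pairing identifies $T^*V$ with the space of representations of the doubled quiver. Let $\Lambda\subset T^*V$ be the set of nilpotent representations on which the moment map of $G$ vanishes. Its points are the nilpotent modules over the preprojective algebra. It is a conic Lagrangian subvariety~\cite[\S12]{Lu}, so every member of its set $\Irr\Lambda$ of irreducible components has the form $T^*_S$.

At $w=(y,v)$, the image of $d\pi$ is spanned by the representations preserving $y$ and the tangent space to $Gv$. Hence $\Lambda_\nu$ consists of those $(v,\xi)\in\Lambda$ having a flag of type $\nu$ that is preserved by $v$ and whose every step is mapped by $\xi$ into the previous step.

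Call a type \emph{pure} if each of its terms is supported at a single vertex. Every type has a pure refinement with the same map $W\to V$, obtained by filtering each quotient one vertex at a time, sinks first. By the decomposition theorem~\cite{BBD}, $L_\nu$ is a direct sum of shifts of simple perverse sheaves, which we call its \emph{simple summands}. Let $\cP$ be the set of all simple summands of all the $L_\nu$.

By~\cite{Lu} and~\cite[\S5]{KS}, the finite sets $\cP$ and $\Irr\Lambda$ have the same cardinality. We need the following refinement, in which $\CC$ denotes the characteristic cycle. It is known; see~\cite[\S6]{KS}, \cite{He}, and~\cite{FL}. We recall the argument because the coefficient $1$ is essential for us.

\begin{proposition}\label{P:triangular}
There are a total order on $\Irr\Lambda$ and a bijection $Z\mapsto P_Z$ from $\Irr\Lambda$ to $\cP$ such that
\[
 \CC(P_Z)=[Z]+\sum_{Z'>Z}m_{Z,Z'}[Z'],\qquad m_{Z,Z'}\geq0.
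\]
\end{proposition}

\begin{proof}
Fix a sequence $i_1,i_2,\dots$ containing each vertex infinitely often. For $x\in\Lambda$, let $x^0=0$, let $x^k/x^{k-1}$ be the largest submodule of $x/x^{k-1}$ supported at $i_k$, and let $c_k$ be its dimension. A component $Z$ is determined by the sequence $c(Z)=(c_1,c_2,\dots)$ of its general point~\cite[\S5]{KS}. Order the components lexicographically by these sequences.

Let $\nu$ be the pure type $(c_1i_1,c_2i_2,\dots)$ given by $Z$. A module with a flag of type $\nu$ has sequence at least $c(Z)$, and if equality holds, then $(x^k)$ is its only such flag. So every component of $\Ss(L_\nu)$ is at least $Z$.

The scheme $C$ is smooth where equality holds. Indeed, $x$ is obtained from $x/x^1$ by choosing a linear map to $\C^{c_1}$ from the cokernel of the total map leaving the vertex $i_1$ in $x/x^1$. That map is injective, so the choices form a vector bundle, and smoothness follows by induction. Thus $C\to\Lambda$ is an isomorphism over a general point $(v,\xi)$ of $Z$. If $g$ is a function near $v$ such that the graph of $dg$ meets $Z$ transversally at $(v,\xi)$, then $g\circ\pi$ has exactly one critical point over $v$, and it is nondegenerate. The vanishing cycles of $L_\nu$ for $g$ at $v$ therefore have total dimension one. Hence exactly one simple summand $P_Z$ of $L_\nu$ has $Z$ in its singular support, and the multiplicity is one. The $P_Z$ are distinct by triangularity, so they exhaust $\cP$.
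\end{proof}

\section{Monodromy of Schubert intersections}\label{S:mono}

\subsection{The simple summands}

From now on, $\nu$ has three terms, some of which may be zero. The quiver is arbitrary.

\begin{theorem}\label{T:summands}
For $Z\in\Irr\Lambda$, the following are equivalent.
\begin{enumerate}
\item $P_Z$ is a simple summand of $L_\nu$.
\item $Z\subset\Ss(L_\nu)$.
\item $Z\subset\Lambda_\nu$.
\end{enumerate}
\end{theorem}

This follows from a count, which is proved in Sections~\ref{S:trace} and~\ref{S:lift}.

\begin{lemma}\label{L:count}
The complex $L_\nu$ has at least $|\cS|$ pairwise nonisomorphic simple summands.
\end{lemma}

\begin{proof}[Proof of Theorem~$\ref{T:summands}$]
Proposition~\ref{P:triangular} shows that (1) implies (2), and we have seen that (2) implies (3). Exactly $|\cS|$ components satisfy (3). By Lemma~\ref{L:count}, at least as many satisfy~(1).
\end{proof}

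\subsection{Proof of Theorem~\ref{T:main}}

By~\eqref{E:submersive}, we have $D\in\cS$. By Theorem~\ref{T:summands}, the sheaf $P=P_{T^*_D}$ is a simple summand of $L_\nu$. Its support is irreducible and contains $D$, so it is either $D$ or $V$. If it were $D$, the stalk of $P$ would give nonzero classes in $H^*(X_0)$ that specialize to zero. Thus $P$ is the intermediate extension of an irreducible local system $H$, which is a constituent of $H^*(X,\C)$.

On a small disc transverse to $D$ at a general point, $P$ is a shift of $j_*H$, where $j$ is the inclusion of the punctured disc. The multiplicity of $T^*_D$ in $\CC(P)$ is therefore $\dim H-\dim H^{T_D}$. By Proposition~\ref{P:triangular},
\begin{equation}\label{E:rankone}
 \operatorname{rank}\,(T_D-1)|_H=1.
\end{equation}

The dual of $H$ and its conjugates under automorphisms of $\C$ are also constituents of $H^*(X,\C)$. Their intermediate extensions have the same characteristic cycle as $P$, so they are isomorphic to $H$ by Proposition~\ref{P:triangular}. Hence $H^{\oplus e}=H_D\otimes\C$ for some irreducible rational constituent $H_D$, whose endomorphisms form a division algebra of dimension $e^2$. This algebra acts on $(T_D-1)H_D$, which has dimension $e$ by~\eqref{E:rankone}. Thus $e=1$. Being absolutely irreducible and self-dual, $H_D$ has an invariant nondegenerate form that is symmetric or alternating. By~\eqref{E:rankone}, $T_D$ is a reflection or a transvection, respectively. Since $Z\mapsto P_Z$ is injective, this proves (1).

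Choose a vector spanning $(T_D-1)H_D$, and call its images under monodromy \emph{roots}. The roots span $H_D$. Partition them by the equivalence relation generated by non-orthogonality, and let $H_1,\dots,H_k$ be the spans of the classes. These are mutually orthogonal, so they are nondegenerate and their sum is direct. Monodromy permutes them transitively. Each conjugate of $T_D$ acts nontrivially on just one of them, so the conjugates generate a product $N_1\times\dots\times N_k$. An $N_j$-stable subspace of $H_j\otimes\C$ contains every root of $H_j$ to which it is not orthogonal. It follows that $N_j$ acts absolutely irreducibly on $H_j$.

Suppose that $N_j$ is finite. Then it is an irreducible finite reflection group defined over $\Q$, that is, a Weyl group. All our roots have the same norm. In a Weyl group with two root lengths, the ratio of the norms is $2$ or $3$, which is not a rational square. So the type is $A$, $D$, or $E$.

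Suppose that $N_j$ is infinite, and let $\mathfrak g$ be the Lie algebra of its Zariski closure. By Deligne~\cite[\S4.2]{HodgeII}, the Zariski closure of the whole monodromy group has semisimple Lie algebra. Since $\prod_j N_j$ is normal in the image of that group, $\mathfrak g$ is semisimple as well.

We claim that $\mathfrak g$ acts irreducibly on $H_j\otimes\C$. Its isotypic components are permuted transitively by $N_j$ and have dimension at least two. An element fixing a hyperplane fixes a nonzero vector in each component, so it preserves each of them. Hence there is only one. Write it as $A\otimes B$, with $\mathfrak g$ acting irreducibly on $A$. Every generator of $N_j$ has the form $T_A\otimes T_B$. If $\dim B\geq2$, then all the subspaces $A\otimes b$ and $a\otimes B$ with $a,b\neq0$ contain nonzero fixed vectors, which forces $T_A$ and $T_B$ to be scalars. This is impossible, and the claim follows.

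An irreducible semisimple subalgebra of $\mathfrak{sl}(H_j\otimes\C)$ that is normalized by an element $T$ with $T-1$ of rank one is special linear, orthogonal, or symplectic~\cite[Theorems~1.4 and~1.5]{Ka}. In view of the invariant form and the determinants of the generators, the closure of $N_j$ is $Sp(H_j)$ or $O(H_j)$. \qed

\subsection{Finite Schubert problems}

\begin{proof}[Proof of Corollary~$\ref{C:finite}$]
We may assume that there are $N\geq2$ solutions. The Galois group is transitive because $W$ is irreducible. As $V$ is simply connected, there is a discriminant component $D$. Since $\pi^{-1}(D)$ has codimension one in $W$, the fiber $X_0$ is finite, and each of its points is a limit of points in general fibers. So specialization is injective and Theorem~\ref{T:main} applies.

The group is finite, so $T_D$ is a reflection on $H_D$. The determinant of $H_D$ is then a character of order two, and so the group is not the alternating group. If the group is doubly transitive, then $\Q^N=\Q\oplus H_D$. In this case $T_D$ is a permutation with $T_D-1$ of rank one, that is, a transposition, and the group is the full symmetric group. The last assertion follows from the double transitivity proved in~\cite{SW}.
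\end{proof}

\section{Traces of correspondences}\label{S:trace}

For a simple summand $P$ of $L_\nu$, let $\chi_P(v)$ be the Euler characteristic of its stalk at $v$. Let $\Theta$ be the space of functions on $V$ spanned by the $\chi_P$. We prove Lemma~\ref{L:count} by finding $|\cS|$ independent functions in $\Theta$. Localizing a trace by specializing to a normal cone is a familiar idea; compare~\cite{GM} and~\cite[\S9.6]{KSch}.

\subsection{A local trace formula}

A $d$-dimensional cycle $z$ on $W\times_VW$ defines an endomorphism of $L_\nu$~\cite[\S8.6]{CG}. Let $\theta_z(v)$ be its alternating trace on the stalk cohomology $H^*(\pi^{-1}(v))$. The endomorphism respects the perverse filtration. On each graded piece it is a sum of matrices acting on the multiplicity spaces of the simple summands. Hence $\theta_z\in\Theta$.

Choose analytic coordinates centered at $v$, a small closed ball $B$ in these coordinates, and put $U=\pi^{-1}(B)$. This is a compact manifold with boundary that retracts onto $\pi^{-1}(v)$. Let $\zeta$ be a smooth vector field on $U$ pointing inward along $\partial U$, and let $\phi_t$ be its flow. Write $[z]$ for the class of $z$ in $H^{2d}(W\times W)$ with supports in $W\times_VW$. For small $t>0$,
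\begin{equation}\label{E:Lefschetz}
 \theta_z(v)=\int_{(U,\partial U)}(\mathrm{id},\phi_t)^*[z].
\end{equation}
To see this, let $U'\supset\phi_t(U)$ be the preimage of a slightly smaller ball. Then $\partial U\times U'$ misses $W\times_VW$. So $[z]$ restricts to an element of $H^*(U,\partial U)\otimes H^*(U')$. Under Poincar\'e--Lefschetz duality, this element is the operator defined by $z$ on $H^*(U)=H^*(U')$. As $\phi_t$ induces the identity on this space, the integral in~\eqref{E:Lefschetz} is its alternating trace.

\subsection{Specialization to tangent vectors}

For a smooth variety $W$, let $\cD_W\to\C$ be the deformation of $W\times W$ to the normal cone of the diagonal~\cite[Chapter~5]{Fu}. It is smooth, with fiber $W\times W$ over $t\neq0$ and fiber $TW$ over $t=0$. The map $(\pi(w')-\pi(w))/t$ extends to a morphism $\cD_W\to V$, which equals $d\pi$ on $TW$. Let $\cZ$ be its zero set. Over $t\neq0$ this is the constant family with fiber $W\times_VW$, and its fiber over $0$ is
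\[
 K=\{\,\text{tangent vectors to $W$ that are killed by }d\pi\,\}.
\]
All Chow groups below have rational coefficients. For $\cC\in A_{d+1}(\cZ)$, write $\cC_t$ for its Gysin restriction to the fiber over $t$. The next lemma is the only place where the number of terms of $\nu$ matters. It is proved in Section~\ref{S:lift}.

\begin{lemma}\label{L:lift}
The map $A_{d+1}(\cZ)\to A_d(K)$ given by $\cC\mapsto\cC_0$ is surjective.
\end{lemma}

A class $\alpha\in A_d(K)$ gives a class $[\alpha]\in H^{2d}(TW,TW\smallsetminus K)$. The vector field $\zeta$ avoids $K$ along $\partial U$, so we may pull $[\alpha]$ back to $(U,\partial U)$.

\begin{lemma}\label{L:tau}
For each $\alpha\in A_d(K)$ there is a function $\tau_\alpha\in\Theta$ such that
\[
 \tau_\alpha(v)=\int_{(U,\partial U)}\zeta^*[\alpha]
\]
for all $v$ and all choices of $U$ and $\zeta$ as above.
\end{lemma}

\begin{proof}
By Lemma~\ref{L:lift}, write $\alpha=\cC_0$. The homology class of $\cC_t$ on $W\times_VW$ is the same for all $t\neq0$. Set $\tau_\alpha=\theta_{\cC_1}$. The maps $s_t\colon U\to\cD_W$ given by
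\[
 s_0=\zeta,\qquad s_t(w)=(w,\phi_t(w),t)\quad(t>0)
\]
form a continuous family. For small $t\geq0$ they send $\partial U$ into the complement of $\cZ$. Hence $\int s_t^*[\cC]$ does not depend on $t$. For $t>0$ it equals $\tau_\alpha(v)$ by~\eqref{E:Lefschetz}, and for $t=0$ it is the stated integral.
\end{proof}

\subsection{Proof of Lemma~\ref{L:count}}

Fix $S\in\cS$. We construct a cycle $\alpha$ on $K$ such that $\tau_\alpha$ vanishes off $S$ and is nonzero at a general point of $S$. When $\cS$ is ordered by dimension, these functions are triangular. They are therefore independent, and the lemma follows.

\smallskip\noindent\emph{The cycle.}
Consider the irreducible closed subvarieties $R\subset\pi^{-1}(S)$ for which the image of $C|_R$ in $T^*V$ contains $T^*_S$. There is one, since $S\in\cS$. Choose $R$ of least dimension. Let $R^\circ\subset R$ be a smooth dense open subset lying over $S^\circ$ on which $d\pi$ has constant rank. Then $C|_{R^\circ}$ is a vector bundle, and it maps into $T^*_S$ by~\eqref{E:submersive}. By minimality, a general point of $T^*_S$ has no preimage over $R\smallsetminus R^\circ$.

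The map $C|_{R^\circ}\to T^*_S$ is generically finite. Otherwise the closure of a general fiber would be a projective subvariety of $R$ of positive dimension. It would meet the preimage of a general hyperplane section of $Y$, contradicting minimality. Comparing dimensions gives
\begin{equation}\label{E:dimR}
 \dim R=\operatorname{rank}d\pi_w\qquad(w\in R^\circ).
\end{equation}
Thus the vector bundle $K|_{R^\circ}$ has total dimension $d$. Let $\alpha$ be its closure in $K$. As $\alpha$ lies over $S$, the function $\tau_\alpha$ vanishes off $S$.

\smallskip\noindent\emph{Moving the vector field.}
Let $(v,\xi)$ be a general point of $T^*_S$. Choose coordinates $(x,u)$ centered at $v$ with $S=\{u=0\}$. Extend $\xi$ as a combination of the $du_j$ with constant coefficients. Take $B$ small enough that $B\cap S\subset S^\circ$. Fix a Hermitian metric on $W$. For $0\leq\lambda\leq1$, put
\[
 \eta_\lambda=\sum_j\bar x_j\,dx_j+\sum_j\bar u_j\,du_j+\lambda\xi,
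\]
and let $\zeta_\lambda$ be minus the vector field dual to $\pi^*\eta_\lambda$. Then $\zeta_\lambda$ is orthogonal to $\ker d\pi$, so it lies in $K$ only where $\pi^*\eta_\lambda=0$. The field $\zeta_0$ points inward along $\partial U$.

By~\eqref{E:submersive}, $\pi^*\eta_\lambda$ can vanish at a point over $S$ only if $x=0$, that is, only over $v$. So $\zeta_\lambda(\partial U)$ misses the support of $\alpha$ for every $\lambda$, and we may compute $\tau_\alpha(v)$ using $\zeta_1$. This field meets $\alpha$ exactly at the points $w\in R$ over $v$ with $\xi\circ d\pi_w=0$. These form a nonempty finite subset of $R^\circ$.

\smallskip\noindent\emph{The local contributions.}
The contribution of such a point is the local degree of $\zeta_1$ as a section of $TW/\ker d\pi$ over $R^\circ$. The metric identifies this bundle conjugate-linearly with $(\im d\pi)^*$, which has rank $\dim R$ by~\eqref{E:dimR}. So the contribution is $(-1)^{\dim R}$ times the local degree of the section $\eta_1|_{\im d\pi}$.

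By~\eqref{E:submersive}, we have $\im d\pi=TS\oplus I$, where $I$ is the holomorphic subbundle on which every $dx_j$ vanishes. In this splitting, the section is $(\bar x,\xi|_I)$. Its local degree is $(-1)^{\dim S}$ times that of the holomorphic section $(x,\xi|_I)$, and the local degree of a holomorphic section at an isolated zero is positive. All the contributions therefore have the same sign, and $\tau_\alpha(v)\neq0$. \qed

\section{Proof of Lemma~\ref{L:lift}}\label{S:lift}

We stratify $\cZ$ so that every stratum of $K$ deforms. This rests on a comparison between tangent vectors to a flag manifold and pairs of flags.

\subsection{Tangent vectors and pairs of flags}

Let $t\in\C$. A \emph{$t$-pair} on a vector space $E$ is a flag $E_1\subset E_2\subset E_3=E$ together with a second flag of the same dimensions if $t\neq0$, or with a tangent vector to the flag manifold at $E_\bullet$ if $t=0$. Thus the $t$-pairs are the points over $t$ in the deformation space of the flag manifold. We may describe one by an endomorphism $a$ of $E$: the second flag is $(1+ta)E_\bullet$, and the tangent vector is $a$ modulo the endomorphisms preserving $E_\bullet$.

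Call a linear map \emph{filtered} if it respects the first flags. A \emph{morphism} of $t$-pairs $(E_\bullet,a)\to(E'_\bullet,a')$ is a filtered map $h$ such that
\begin{equation}\label{E:morphism}
 (1+ta')^{-1}(ha-a'h)\quad\text{is filtered}.
\end{equation}
For $t\neq0$, this says that $h$ respects the second flags as well, since
\[
 (1+ta')^{-1}h(1+ta)=h+t(1+ta')^{-1}(ha-a'h).
\]
By~\eqref{E:morphism}, the spaces of morphisms are kernels of linear maps that vary algebraically with the pairs and with $t$.

For a nonempty subset $I\subset\{1,2,3\}$, write $i^+$ and $i^-$ for the successor and predecessor of $i$ in $I$. Let $A_I(t)$ be the $t$-pair with basis $\{e_i\mid i\in I\}$, where $E_s$ is spanned by the $e_i$ with $i\leq s$, and where $ae_i=e_{i^+}$ and $ae_{\max I}=0$.

\begin{lemma}\label{L:seven}
\hfill
\begin{enumerate}
\item Every $0$-pair is a direct sum of copies of the $A_I(0)$, and these have local endomorphism rings.
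\item For every $t$, the number $\dim\Hom(A_I(t),A_J(t))$ is the entry in row $I$ and column $J$ of the following invertible matrix.
\[
\begin{array}{c|ccccccc}
   &1&2&3&12&13&23&123\\\hline
1  &1&0&0&0&0&0&0\\
2  &1&1&0&2&0&0&1\\
3  &1&1&1&2&2&2&3\\
12 &2&0&0&2&0&0&1\\
13 &2&0&0&2&2&0&2\\
23 &2&2&0&4&2&2&4\\
123&3&1&0&4&2&1&4
\end{array}
\]
\item Let $A'$ be a direct sum of copies of the $A_J(t)$, and let $A$ be any $t$-pair. If $\dim\Hom(A_I(t),A)=\dim\Hom(A_I(t),A')$ for all $I$, then $A\simeq A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Split the flag as $E=Q_1\oplus Q_2\oplus Q_3$. A tangent vector consists of blocks $a_{ji}\colon Q_i\to Q_j$ for $i<j$. Changing the splitting adds $pa_{31}$ to $a_{21}$ and $a_{31}q$ to $a_{32}$, where $p\colon Q_3\to Q_2$ and $q\colon Q_2\to Q_1$ are arbitrary. Choose a complement $Q_1'$ to $\ker a_{31}$ and a complement $Q_3'$ to $\im a_{31}$. We may then arrange that $a_{21}(Q_1')=0$ and $\im a_{32}\subset Q_3'$. Now $Q_1'\oplus\im a_{31}$ splits off as a sum of copies of $A_{13}(0)$. What remains is a diagram $\ker a_{31}\to Q_2\to Q_3'$. This is a direct sum of interval diagrams, which are the other six $A_I(0)$. An endomorphism of $A_I(0)$ is triangular with equal diagonal entries, so the endomorphism ring is local.

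(2) A filtered map $A_I(t)\to A_J(t)$ has entries $h_{ij}$, the coefficient of $e_j$ in $he_i$, for $i\in I$ and $j\in J$ with $j\leq i$. When $t=0$, condition~\eqref{E:morphism} reads
\[
 h_{i^+,j}=h_{i,j^-}\qquad(i\in I,\ j\in J,\ i<j),
\]
where a symbol that is not among the entries stands for zero. Solving these equations gives the table.

When $t\neq0$, a pair of flags has a basis adapted to both. Each basis vector has a bidegree, recording the first step of each flag that contains it. The dimension of a space of morphisms is the number of pairs consisting of a basis vector of the source and one of the target whose bidegree is no larger in either coordinate. For $A_I(t)$, take the vectors $e_i+te_{i^+}$, of bidegree $(i^+,i)$, together with $e_{\min I}$, of bidegree $(\min I,\max I)$. Counting gives the same table. For example, $A_{123}(t)$ has bidegrees $(2,1)$, $(3,2)$, and $(1,3)$, giving four independent endomorphisms, while at $t=0$ there are six entries subject to $h_{11}=h_{22}=h_{33}$. Row reduction shows that the determinant has absolute value $4$.

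(3) For $t=0$ this follows from (1) and (2). For $t\neq0$, a $t$-pair is determined by the $3\times3$ matrix counting basis vectors of each bidegree. Since the two flags have the same dimensions, the row sums of this matrix equal its column sums. Such matrices form a vector space of dimension seven. The seven numbers $\dim\Hom(A_I(t),A)$ are linear functions on this space, and they are independent by (2). So they determine the matrix.
\end{proof}

\subsection{Strata and their Chow groups}

A point of $\cD_Y$ over $t$ is a collection $A=(A_i)$ of $t$-pairs, one on each space $M_i$. By~\eqref{E:morphism},
\[
 \cZ=\{(A,v)\in\cD_Y\times V\mid v_{i\to j}\in\Hom(A_i,A_j)\text{ for every arrow }i\to j\}.
\]
By Lemma~\ref{L:seven}(1), the $G$-orbits on $TY$ are indexed by the finitely many arrays $o=(m_{iJ})$ for which $A_i^o(t)=\bigoplus_JA_J(t)^{m_{iJ}}$ has the required dimensions. Put
\[
 n_{iI}(o)=\dim\Hom(A_I(t),A_i^o(t)),
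\]
which is independent of $t$. Let $\cD_o\subset\cD_Y$ be the locus where $\dim\Hom(A_I(t),A_i)=n_{iI}(o)$ for all $i$ and $I$, with its reduced structure. It is locally closed, by semicontinuity. Let $\cZ_o$ be its preimage in $\cZ$, and let $K_o=\cZ_o\cap K$. The $K_o$ partition $K$. Again by semicontinuity,
\begin{equation}\label{E:closure}
 \overline{\cZ_o}\cap K_{o'}\neq\emptyset\ \text{ and }\ o'\neq o
 \quad\Longrightarrow\quad \sum_{i,I}n_{iI}(o')>\sum_{i,I}n_{iI}(o).
\end{equation}

By Lemma~\ref{L:seven}(3), $\cD_o$ is the image of the map $G\times\C\to\cD_Y$ sending $(g,t)$ to $gA^o(t)$. So it is irreducible, and its fiber over $0$ is a single orbit. By Lemma~\ref{L:seven}(2), the spaces $\Hom(A_i,A_j)$ have constant dimension on $\cD_o$, so $\cZ_o\to\cD_o$ is a vector bundle. Therefore $\cZ_o$ is irreducible, and
\begin{equation}\label{E:divisor}
 \operatorname{div}(t)=\mu_o[K_o]\quad\text{on }\cZ_o,\qquad\text{for some integer }\mu_o>0.
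\end{equation}
The spaces $\Hom(A_I(t),A_i)$ likewise form vector bundles $\mathcal H_{iI}$ on $\cD_o$, which we pull back to $\cZ_o$.

\begin{lemma}\label{L:Chow}
Every class in $A_*(K_o)$ has the form $c\cap[K_o]$, where $c$ is a polynomial in the Chern classes of the $\mathcal H_{iI}$ with rational coefficients.
\end{lemma}

\begin{proof}
The variety $K_o$ is a vector bundle over $G/G_o$, where $G_o=\prod_i\operatorname{Aut}A_i^o(0)$. By Lemma~\ref{L:seven}(1), $G_o$ is the semidirect product of a unipotent group and $\prod_{i,J}GL(m_{iJ})$. The group $G$ is an open subset of the $G_o$-representation $\bigoplus_i\End(M_i)$. Hence $A^*(G/G_o)=A^*_{G_o}(G)$ is a quotient of $A^*_{G_o}(\mathrm{pt})$~\cite{EG}. It is thus generated by the Chern classes of the bundles $\mathcal M_{iJ}$ associated to the standard representations of the groups $GL(m_{iJ})$. On this orbit,
\[
 \operatorname{ch}(\mathcal H_{iI})=\sum_J\dim\Hom(A_I(0),A_J(0))\operatorname{ch}(\mathcal M_{iJ}).
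\]
The matrix of coefficients is invertible, so the Chern classes of the $\mathcal H_{iI}$ generate as well.
\end{proof}

\subsection{Lifting cycles}

Let $\alpha\subset K$ be a $d$-dimensional subvariety whose generic point lies in $K_o$. We show that its class lifts, by descending induction on $\sum_{i,I}n_{iI}(o)$.

By Lemma~\ref{L:Chow}, the restriction of this class to $K_o$ is $c\cap[K_o]$ for a homogeneous polynomial $c$. Choose a $(d{+}1)$-cycle on $\cZ_o$ representing $c\cap[\cZ_o]$, and let $\cC$ be its closure in $\cZ$. Then $\cC_0$ is a class on $\overline{\cZ_o}\cap K$. By~\eqref{E:divisor}, its restriction to the open subset $K_o$ is $\mu_o\,c\cap[K_o]$. By the localization sequence, $\mu_o\alpha-\cC_0$ is represented by a cycle on $(\overline{\cZ_o}\cap K)\smallsetminus K_o$. This cycle lifts, by~\eqref{E:closure} and induction, and hence so does $\alpha$. This proves Lemma~\ref{L:lift}, and with it Lemma~\ref{L:count} and Theorems~\ref{T:summands} and~\ref{T:main}. \qed

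\begin{remark}\label{R:three}
The arguments of Sections~\ref{S:mono} and~\ref{S:trace} apply to any type $\nu$ for which the conclusion of Lemma~\ref{L:lift} holds. Our proof of that lemma does not extend to three-step flags. In that case there are fifteen objects $A_I$, while the relative position of two flags is described by only thirteen independent numbers. So the analog of Lemma~\ref{L:seven}(2) is false.
\end{remark}

\end{document}
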